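\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\e}{\varepsilon}
\newcommand{\w}{\omega}
\newcommand{\one}{\mathbf 1}

\title[The limit shape of the East model]{The limit shape of the multidimensional East model and its low temperature asymptotics}
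\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the region reached by the vacancies of the East process on $\Z^d_+$ when the lattice is initially filled and the origin is unconstrained. For every dimension and every vacancy density $q\in(0,1)$ we prove that the front velocity exists in all directions and that this region has a deterministic convex limit shape, as conjectured by Couzini\'e and Martinelli. As $q\to0$ we determine the velocity up to a factor $q^{O(1)}$, uniformly in the direction. In a fixed bulk direction $-\log_2 v=\frac{\theta^2}{2d}+\frac{d+1}{2d}\theta\log_2\theta+O(\theta)$, where $\theta=\log_2(1/q)$, and one dimensional behaviour sets in at slope $q^{1+o(1)}$. We also obtain cutoff in a box for all $q$, all $d$ and all ergodic boundary conditions. The main new tool is a comparison principle, derived from a duality, which replaces the missing attractiveness of the process.
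\end{abstract}
\maketitle

\section{Introduction}
The East process is a kinetically constrained model for glassy dynamics (see \cite{HT} for a survey). Each vertex of the lattice is filled or vacant. It is resampled at rate one, becoming vacant with probability $q$, provided that one of its neighbours in a negative coordinate direction is vacant. Small values of $q$ correspond to low temperature.

A single seed in a filled lattice generates a growing region. For $d=1$ its front obeys a law of large numbers and a central limit theorem \cite{Bl,GLM}. For $d\ge2$ a shape theorem was suggested by Chleboun, Faggionato and Martinelli \cite{CFM2}. Couzini\'e and Martinelli \cite{CM} stated precise conjectures and found the leading order, as $q\to0$, of the upper and lower front velocities in the bulk. The obstacle to the usual subadditive arguments is that the process is not attractive: an extra vacancy may allow the destruction of another one. Here we show that hitting times are nevertheless monotone in the boundary conditions, in distribution. We use this to prove the conjectures, and we then compute the velocity at low temperature in every direction. The statements are in Section \ref{sec:results}.

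\subsection{Notation}
\begin{itemize}
\item $p=1-q$ and $\theta=\log_2(1/q)$. The canonical basis is $e_1,\dots,e_d$, $\one=(1,\dots,1)$, and $|x|$ is the $\ell_1$-norm. Integer parts of vectors are taken coordinatewise.
\item $x\prec y$ means $x_i\le y_i$ for all $i$, and $[x,y]=\{z\in\Z^d:x\prec z\prec y\}$. The \emph{parents} of $x\in\Z^d_+=\{0,1,\dots\}^d$ are the vertices $x-e_i$ lying in $\Z^d_+$. A set $U\subset\Z^d_+$ is an \emph{up-set} if $U+\Z^d_+=U$. Its complement is a \emph{down-set}.
\item A vertex $x$ is \emph{vacant} in $\w$ if $\w_x=0$ and \emph{filled} if $\w_x=1$. A set is filled if all its vertices are. The filled configuration is $\w^*$. The product Bernoulli($p$) measure is $\mu$, and $\mu_B,\Var_B$ are the mean and variance with respect to the variables in $B$.
\item Positive constants $c,C,q_0$ depend only on $d$. Positive constants $\kappa,K$ may also depend on $q$. Their values can change from line to line.
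\end{itemize}

\subsection{The East process on $\Z^d_+$}
Fix a set $\Gamma\subset\Z^d_+$ of \emph{free} vertices with $0\in\Gamma$. A vertex is \emph{unconstrained} if it is free or has a vacant parent. Each vertex carries an independent rate one Poisson clock, and each ring carries an independent Bernoulli($p$) coin. A ring at an unconstrained vertex is \emph{legal}, and the vertex then takes the value of the coin. We write $\PP^\Gamma_\w$ for the law of the process started from $\w$. We omit $\Gamma$ if $\Gamma=\{0\}$ and we omit $\w$ if $\w=\w^*$.

The evolution in a down-set depends only on the clocks and coins in it, and it is reversible with respect to $\mu$. In particular (cf.\ \cite[Section 3]{CFM3}):
\begin{itemize}
\item[(F)] The clocks, together with the coins outside $x+\Z^d_+$, determine the legal rings at $x$. If a time $s$ is determined by the same data and $x$ has a legal ring before $s$, then, given these data, $\w_x(s)$ is Bernoulli($p$).
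\end{itemize}
Let $\gamma_1$ be the infimum over $L$ of the spectral gap of the one dimensional chain on $\{0,\dots,L\}$. By \cite{AD,CMRT}, $\gamma_1>0$ for all $q$, and $\gamma_1=2^{-\frac{\theta^2}{2}(1+o(1))}$ as $q\to0$.

\subsection{Plan of the paper}
Section \ref{sec:results} states the three theorems and compares them with earlier work. Section \ref{sec:tools} presents the comparison principle, a bound on a Dirichlet eigenvalue and a bottleneck estimate. The theorems are proved in Section \ref{sec:proofs}. The two low temperature estimates are proved in Section \ref{sec:tech}, and a local hitting time bound in the Appendix.

\section{The front and the main results}\label{sec:results}
For $x\in\R^d_+$ let $\tau_x$ be the first time at which $\lfloor x\rfloor$ is vacant. For $B\subset\Z^d_+$ let $\tau_B=\min_{x\in B}\tau_x$. Following \cite{CM}, set $S(t)=\{x\in\R^d_+:\tau_x\le t\}$ and, for a unit vector $x$,
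\[
\frac1{v_{\max}(x)}=\liminf_{n\to\infty}\frac{\E\tau_{nx}}n,\qquad
\frac1{v_{\min}(x)}=\limsup_{n\to\infty}\frac{\E\tau_{nx}}n,\qquad
\frac1{\hat v(x)}=\lim_{n\to\infty}\sup_\w\frac{\E_\w\tau_{nx}}n .
\]
It is conjectured in \cite[Section 2]{CM} that $v_{\max}=v_{\min}$ and that $S(t)/t$ converges to a compact set. Both conjectures are true.

\begin{maintheorem}\label{thm:1}
Fix $d\ge1$ and $q\in(0,1)$. There is a continuous, convex, positively homogeneous function $\rho$ on $\R^d_+$, positive away from the origin, with the following properties.
\begin{enumerate}[(A)]
\item For all $x\in\R^d_+$,
\[
\lim_{n\to\infty}\frac{\E\tau_{nx}}n=\lim_{n\to\infty}\sup_\w\frac{\E_\w\tau_{nx}}n=\rho(x).
\]
Thus $v_{\max}(x)=v_{\min}(x)=\hat v(x)=v(x):=1/\rho(x)$ in every direction.
\item Let $\hat S=\{x\in\R^d_+:\rho(x)\le1\}$. For every $\e\in(0,1)$, $\PP$-almost surely,
\[
(1-\e)t\hat S\subset S(t)\subset(1+\e)t\hat S\qquad\text{for all large }t .
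\]
\end{enumerate}
\end{maintheorem}

\begin{remark}
To our knowledge, for $d\ge2$ the velocity was known to exist only along the axes, where the process is one dimensional \cite{Bl}. Lin and Smith \cite{LS} recently proved a shape theorem for the North-East model, whose constraint requires \emph{both} parents to be vacant. There the passage times satisfy an exact recursion in a stationary environment. That recursion has no analogue for the East constraint, and our method is different.
\end{remark}

To describe $\rho$ at low temperature, define for $y\in\R^d_+$, and for $x\in\R^d_+$ with $\|x\|_\infty=1$,
\[
W(y)=\min_{j}\Big(1+\frac{y_j}{\theta}\Big)\prod_{i\ne j}\Big(1+\frac{y_i}{\sqrt\theta}\Big),
\qquad
T(x)=\prod_{k\ge0}\max\Big\{1,\frac1{qW(2^kx)}\Big\}.
\]
For $\theta\ge1$ the minimum is attained at a largest coordinate of $y$. Informally, the front needs one auxiliary vacancy on each dyadic scale, and $W$ counts the useful positions for it.

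\begin{maintheorem}\label{thm:2}
Fix $d\ge1$. For all $q\le q_0$ and all $x\in\R^d_+$ with $\|x\|_\infty=1$,
\[
q^{C}\,T(x)\le\rho(x)\le q^{-C}\,T(x).
\]
\end{maintheorem}

\begin{maincorollary}\label{cor:1}
The following hold as $q\to0$.
\begin{enumerate}[(i)]
\item If the unit vector $x$ is fixed and has exactly $d'$ positive coordinates, then
\[
-\log_2v(x)=\frac{\theta^2}{2d'}+\frac{d'+1}{2d'}\,\theta\log_2\theta+O(\theta).
\]
\item If $x=x(q)$ is a unit vector and $\theta^{-1}\log_2(1/x_i)\to\beta_i\in[0,\infty]$ for each $i$, then
\[
-\frac{\log_2v(x)}{\theta^2}\to\int_0^\infty\Big(1-\sum_{i=1}^d(s-\beta_i)_+\Big)_+ds .
\]
For $d=2$ and $(\beta_1,\beta_2)=(0,\beta)$ this says that $-\frac2{\theta^2}\log_2v(x)\to1-\frac12(1-\beta)_+^2$.
\end{enumerate}
\end{maincorollary}

\begin{remark}
Corollary \ref{cor:1} sharpens each part of \cite[Theorem 1]{CM}.
\begin{enumerate}[(A)]
\item For fixed directions, \cite{CM} gives the first term in (i).
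\item If $\max_i\beta_i<1$, it shows that $\limsup-\frac2{\theta^2}\log_2v_{\min}<1$. For $d=2$ its proof yields the upper bound $1-\frac12(1-\beta)^2$, which turns out to be sharp.
\item For $d=2$ it obtains one dimensional behaviour at slopes below $2^{-\alpha\theta^2}$ with $\alpha>1/4$. By (ii) the true threshold is the much larger slope $2^{-\theta}=q$.
\end{enumerate}
For $d'=1$, the expansion in (i) agrees with that of the one dimensional relaxation time \cite{CFM1,CFM2}, and has the same error term. We do not identify the power of $q$ hidden in it.
\end{remark}

Our last result concerns the chain in $\Lambda_n=\{0,\dots,n\}^d$. An ergodic boundary condition amounts to a set of free vertices $\Gamma_n\subset\{z\in\Lambda_n:\min_iz_i=0\}$ containing the origin. Let $d_n(t)$ be the total variation distance from $\mu$ at time $t$, maximised over the initial configuration, and let
\[
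t_n=\max_{y\in\Lambda_n}\ \min_{z\in\Gamma_n,\,z\prec y}\rho(y-z).
\]

\begin{maintheorem}\label{thm:3}
For all $d\ge1$, $q\in(0,1)$, $\e\in(0,1)$ and every sequence $(\Gamma_n)$ as above, $t_n=\Theta(n)$ and
\[
\lim_{n\to\infty}d_n((1-\e)t_n)=1,\qquad\lim_{n\to\infty}d_n((1+\e)t_n)=0 .
\]
\end{maintheorem}

\begin{remark}
For $d\ge2$, cutoff was known only for $\Gamma_n=\{0\}$, either for small $q$ \cite{CM}, or for $q$ near $1$ under a condition on oriented percolation thresholds \cite{CaM}. Those papers bound the cutoff window by $n^{2/3}$, whereas we only get $o(n)$. The case of other boundary conditions is raised in both.
\end{remark}

\section{Three key tools}\label{sec:tools}

\subsection{A comparison principle}
\begin{definition}[Driven chain]
Let $V\subset\Z^d_+$ be finite and fix the clock rings in $V$. Let $\cS$ be a locally finite subset of $V\times[0,\infty)$, whose points we call \emph{sources}. The chain \emph{driven by} $\cS$ starts with $V$ filled. A ring at $x$ resamples $x$ if $x$ has a vacant parent in $V$. A source $(x,s)$ resamples $x$ at time $s$ unconditionally. At equal times, rings act before sources. Given $B\subset V$ and $t\ge0$, let $\pi(\cS)$ be the probability, over the coins only, that $B$ contains a vacancy at some time in $[0,t]$.
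\end{definition}

\begin{proposition}\label{prop:comp}
\begin{enumerate}[(a)]
\item If $\cS\subset\cS'$ then $\pi(\cS)\le\pi(\cS')$.
\item $\pi(\cS\cup\cS')\le\pi(\cS)+\pi(\cS')$.
\item Suppose that all the sources of $\cS$ and $\cS'$ sit at vertices with no parent in $V$, and that for each $(z,s')\in\cS'$ there is $(z,s)\in\cS$ with $s\le s'$. Then $\pi(\cS)\ge q\,\pi(\cS')$.
\end{enumerate}
\end{proposition}

The proof uses a duality given by a single site change of basis. This technique is due to Sudbury and Lloyd \cite{SL1,SL2}, who applied it to the biased annihilating branching process. The point here is that the duality exchanges sources and observations.

\begin{proof}
On $L^2(\{0,1\}^V,\mu)$ let $P_x$ be multiplication by $\w_x$ and let $M_x=\mu_x$. For $A\subset V$ let $P_A,M_A$ be the products over $x\in A$. If $\mathcal N_x$ is the set of parents of $x$ in $V$, the Markov kernel of a ring at $x$ is the self-adjoint operator
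\[
U_x=I-(I-P_{\mathcal N_x})(I-M_x).
\]
A source at $x$ has kernel $M_x$. List the rings and the sources up to time $t$ chronologically. Insert $P_B$ after the operations of each time at which there is a ring or a point of $\cS\cup\cS'$. If $O_1,\dots,O_m$ is the resulting list, then
\[
1-\pi(\cS)=(O_1\cdots O_m1)(\w^*)=p^{-|V|/2}\langle a^{\otimes V},O_1\cdots O_m\,b^{\otimes V}\rangle,
\]
where $a(\w_x)=\w_x/\sqrt p$ and $b(\w_x)=1$ are unit vectors of the single site space.

On that space $P_x$ and $M_x$ are the orthogonal projections onto $a$ and $b$. Let $R$ be the tensor product of the reflections exchanging $a$ and $b$, and write $\hat O=ROR$. Then $\hat P_x=M_x$, $\hat M_x=P_x$ and
\[
\hat U_x=P_x+(I-P_x)M_{\mathcal N_x}.
\]
The last operator is again a Markov kernel: if $x$ is vacant, all its parents are resampled. Conjugating by $R$ and taking adjoints, we get
\[
1-\pi(\cS)=(\hat O_m\cdots\hat O_11)(\w^*).
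\]
Consider then the \emph{dual chain}. It starts with $V$ filled, reads the list backwards, applies $\hat U_x$ at each ring, and resamples $B$ at each occurrence of $P_B$. It is the same for $\cS$, $\cS'$ and $\cS\cup\cS'$. The last identity says that
\[
\pi(\cS)=\text{Prob}\big(\text{the dual chain is vacant at $z$ at time $s$, for some }(z,s)\in\cS\big).
\]
This proves (a) and (b).

For (c), let $A$ be the set of vertices with no parent in $V$. In the dual chain they influence no other vertex. Condition on the dual evolution in $V\setminus A$, which determines when the vertices of $A$ are resampled. The dual chain can be vacant at $(z,s')\in\cS'$ only if it resamples $z$ before reaching time $s'$. In that case it resamples $z$ before reaching the time $s\le s'$ of a source $(z,s)\in\cS$, and so it is vacant at $(z,s)$ with conditional probability $q$.
\end{proof}

Driven chains appear as follows. Let $V$ be the intersection of an up-set $U$ with a finite down-set, and let $V$ be initially filled. Condition on all the clocks and on the coins outside $U$. We call this \emph{conditioning below $U$}. The process in $V$ is then the chain driven by the rings at vertices of $V$ which are free or have, at that time, a vacant parent outside $U$.

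We also need the \emph{seeded process}. In it the origin is vacant forever, the other vertices are initially filled, and no vertex is free. Let $\sigma_y,\sigma_B$ be its hitting times. For $\alpha>0$ let $G_\alpha(y)=\E e^{-\alpha\sigma_y}$, with $G_\alpha=0$ outside $\Z^d_+$.

\begin{corollary}\label{cor:SL}
\begin{enumerate}[(i)]
\item $\PP^\Gamma(\tau_y\le t)\le\sum_{z\in\Gamma,\,z\prec y}\PP(\sigma_{y-z}\le t)$. In particular $\sigma_y$ is stochastically smaller than $\tau_y$ under $\PP$.
\item If $D\ni0$ is a down-set and $y\notin D$, then
\begin{equation}\label{eq:SL}
G_\alpha(y)\le\sum_{z\in D}\ \sum_{i:\,z+e_i\notin D}G_\alpha(z)\,G_\alpha(y-z-e_i).
\end{equation}
\end{enumerate}
\end{corollary}

\begin{proof}
Let $B=\{y\}$, and suppose that all the sources of $\cS'$ sit at one vertex $z$ and occur at times $\ge s$. Only $[z,y]$ matters, and in it $z$ has no parent. So (c) gives $\pi(\cS')\le q^{-1}\pi(\{(z,s)\})$. The single source $(z,s)$ leaves $z$ vacant forever with probability $q$, and otherwise does nothing. After averaging over the clocks in $[z,y]\setminus\{z\}$, the bound becomes $\PP(s+\sigma_{y-z}\le t)$.

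For (i), condition below $\Z^d_+$, split the sources according to their vertex, and use (b) and this bound with $s=0$. For (ii), condition the seeded process below $D^c$ and split the sources according to the edge $(z,z+e_i)$ which produces them. Those produced by $z$ occur after $\sigma_z$, which is independent of the clocks in $D^c$. Hence $\PP(\sigma_y\le t)\le\sum_{z,i}\PP(\sigma_z+\sigma'_{y-z-e_i}\le t)$, with $\sigma'$ an independent copy of $\sigma$. Integrate against $\alpha e^{-\alpha t}dt$.
\end{proof}

Inequality \eqref{eq:SL} is an analogue of Simon's inequality for ferromagnets \cite{Si}.

\subsection{A Dirichlet eigenvalue}
For $y\in\Z^d_+$ let $\cD(f)=\sum_{x\in[0,y]}\mu(c_x\Var_xf)$, where $c_x$ is the indicator that $x$ is unconstrained when $\Gamma=\{0\}$. Let
\[
\lambda(y)=\inf\big\{\cD(f)/\mu(f^2):\ f:\{0,1\}^{[0,y]}\to\R,\ f\not\equiv0,\ f=0\text{ on }\{\w_y=0\}\big\}.
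\]
Such functions satisfy $\mu(\Var_yf)=q\mu(f^2)$. Keeping in $\cD$ only an oriented path from $0$ to $y$, we get $\lambda(y)\ge q\gamma_1$. At low temperature the following bound is much better. It is proved in Section \ref{sec:eig}.

\begin{proposition}\label{prop:eig}
For $q\le q_0$ and $q^{-2}\le\|y\|_\infty\le q^{-4}$,
\[
\frac1{\lambda(y)}\le q^{-C}\prod_{0\le k\le\log_2\|y\|_\infty}\max\Big\{1,\frac1{qW(2^{-k}y)}\Big\}.
\]
\end{proposition}

The eigenvalue controls hitting times from any initial state. The next lemma is a version, valid for all $q$ and $\Gamma$, of an estimate in \cite[Section 3.1]{CM}, which builds on \cite{CFM3}. The lemma and its corollary are proved in the Appendix.

\begin{lemma}\label{lem:local}
Let $x$ be unconstrained in $\w$, let $u\in\Z^d_+$ and $k\in\{1,2,\dots\}$, and put $\lambda_*=\min_{w\in[0,k\one]}\lambda(u+w)$. Then, for all $t>0$,
\[
\PP^\Gamma_\w(\tau_{x+u}>t)\le2p^k+(k+1)^d(pq)^{-(|u|+k+1)^d}\exp\Big(-\frac{t\lambda_*}{2(k+1)^d}\Big).
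\]
\end{lemma}

\begin{corollary}\label{cor:lin}
There are $K_0\ge1$ and $\kappa>0$, depending only on $d$ and $q$, such that if $x$ is free or vacant in $\w$, then
\[
\PP^\Gamma_\w(\tau_{x+u}>t)\le K_0e^{-t^\kappa}\qquad\text{for all }u\in\Z^d_+,\ t\ge K_0|u| .
\]
By the strong Markov property, the same bound holds for $\tau_{x+u}-\tau_x$ and any $x$.
\end{corollary}

\subsection{A bottleneck adapted to the direction}
The last tool says that a box slightly wider than the direction $x$ is hard to cross lengthwise. It is proved in Section \ref{sec:bott}.

\begin{proposition}\label{prop:bott}
Let $q\le q_0$ and $x_1=\|x\|_\infty=1$. There is a box $D=\prod_i\{0,\dots,L_i-1\}$, with $|D|\le1/q$ and $L_i\ge6d\,x_iL_1$ for $i\ge2$, such that
\[
\PP(\sigma_u\le t)\le(1+t)\,q^{-C}/T(x)\qquad\text{for all $t\ge0$ and all $u\in D$ with }u_1=L_1-1 .
\]
\end{proposition}

\section{Proof of Theorems \ref{thm:1}, \ref{thm:2} and \ref{thm:3}}\label{sec:proofs}

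\subsection{Proof of Theorem \ref{thm:1}: (A)}
Let $\cF_w$ be generated by the clocks and coins in $[0,w]$. The following lemma replaces subadditivity. The idea is to delete sources so as to freeze a vacancy near $w$.

\begin{lemma}\label{lem:restart}
Let $w,u\in\Z^d_+$ with $u\ne0$, let $k\ge1$ and $y=w+u+ke_1$, and suppose that $[w+e_1,y]$ is filled in $\w$. There is an $\cF_w$-measurable variable $\xi\ge0$ with $\E^\Gamma_\w\xi\le Ke^{-k^\kappa}$ such that, for all $t\ge0$,
\[
\PP^\Gamma_\w(\tau_y-\tau_w>2K_0k+t\mid\cF_w)\le\PP(\tau_u>t)+\xi .
\]
\end{lemma}

\begin{proof}
Let $s=\tau_w+K_0k$ and $I=\{w+je_1:1\le j\le k\}$. By Corollary \ref{cor:lin}, all the vertices of $I$ have a legal ring before $s$, except with probability $kK_0e^{-k^\kappa}$. Applying (F) to them one after the other, we see that the event $F$ that $I$ is filled at time $s$ has probability at most $p^k+kK_0e^{-k^\kappa}$.

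Condition below $w+e_1+\Z^d_+$. This determines $s$, and the process in $V=[w+e_1,y]$ is a driven chain. Let $\w'$ be the chain obtained, with the same clocks and coins, by deleting the sources after time $s$. By Proposition \ref{prop:comp}(a), its hitting time $\tau'_y$ is conditionally stochastically larger than $\tau_y$.

For $z\in I$ let $F_z$ be the event that $z$ is the lowest vacancy of $I$ at time $s$. It is the same event for both chains. The parents in $V$ of the vertices of $I$ lie in $I$. Hence, on $F_z$, the vertex $z$ is vacant in $\w'$ at all times after $s$. Now condition below $(z+\Z^d_+)\setminus\{z\}$, which determines $F_z$. On $F_z$, the restriction of $\w'$ to $[z,y]\setminus\{z\}$ is a driven chain whose sources include all the rings after $s$ at the vertices $z+e_i$. These sources alone would produce the seeded process started from $z$ at time $s$. Its clocks are independent of $F_z$ and $\cF_w$. So (a) gives
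\[
\PP^\Gamma_\w(F_z,\ \tau'_y>s+t\mid\cF_w)\le\PP^\Gamma_\w(F_z\mid\cF_w)\,\PP(\sigma_{y-z}>t).
\]
Finally $y-z=u+je_1$ with $0\le j<k$. By Corollaries \ref{cor:SL}(i) and \ref{cor:lin},
\[
\PP(\sigma_{y-z}>t+K_0k)\le\PP(\tau_{y-z}>t+K_0k)\le\PP(\tau_u>t)+K_0e^{-k^\kappa}.
\]
Sum over $z$ and take $\xi=\PP^\Gamma_\w(F\mid\cF_w)+K_0e^{-k^\kappa}$.
\end{proof}

\subsubsection{Existence of the limit}
We let $n\to\infty$ through the reals. By symmetry and scaling we may then assume $x_1=\|x\|_\infty=1$, and the limit will be homogeneous. Fix $\Gamma$, $\w$ and a vertex $w_0$ which is free or vacant in $\w$. For $1\le N\le n$ put
\[
k=\lceil\sqrt N\rceil,\quad m=\Big\lfloor\frac n{N+k}\Big\rfloor,\quad w_j=w_0+j(\lfloor Nx\rfloor+ke_1),\quad y=w_0+\lfloor nx\rfloor .
\]
Then $w_m\prec y$ and $|y-w_m|\le C(N+n/\sqrt N)$. Let $j_*\le m$ be the least index such that $[w_j+e_1,w_{j+1}]$ is filled in $\w$ for all $j_*\le j<m$. Either $j_*=0$, or $w_{j_*}$ lies above a vacancy of $\w$ at distance at most $CN$. With $\Delta_j=(\tau_{w_{j+1}}-\tau_{w_j})_+$ we have
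\begin{equation}\label{eq:split}
\tau_y\le\tau_{w_{j_*}}+\sum_{j_*\le j<m}\Delta_j+(\tau_y-\tau_{w_m})_+ .
\end{equation}
By Corollary \ref{cor:lin} there is $M=KN$ such that $\tau_{w_{j_*}}$ and each $\Delta_j$ exceed $t\ge M$ with probability at most $K_0e^{-t^\kappa}$. The same holds for the last term when $t\ge K(N+n/\sqrt N)$. Integrating Lemma \ref{lem:restart}, we get for $j_*\le j<m$
\begin{equation}\label{eq:inc}
\E^\Gamma_\w(\Delta_j\wedge M\mid\cF_{w_j})\le\E\tau_{Nx}+2K_0k+M\xi_j,\qquad\E^\Gamma_\w\xi_j\le Ke^{-k^\kappa}.
\end{equation}
Taking expectations in \eqref{eq:split} therefore gives
\begin{equation}\label{eq:mean}
\frac{\E^\Gamma_\w\tau_{w_0+\lfloor nx\rfloor}}n\le\frac{\E\tau_{Nx}}N+\frac K{\sqrt N}+\frac{KN}n ,
\end{equation}
uniformly in $\Gamma,\w,w_0$. Take $w_0=0$, let $n\to\infty$, and then take the $\liminf$ in $N$. This shows that the two limits in (A) exist and are equal. We call their value $\rho(x)$.

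\subsubsection{First properties of $\rho$}
Corollary \ref{cor:lin} gives $\rho(x)\le K|x|$. If $\tau_y\le t$, the vertices of some oriented path from $0$ to $y$ ring in order before $t$. This has probability at most $(dt)^{|y|}/|y|!$, so $\rho(x)\ge c|x|$. The strong Markov property at $\tau_{nx}$ and the uniform bound \eqref{eq:mean} give $\rho(x+x')\le\rho(x)+\rho(x')$. So $\rho$ is convex, and
\begin{equation}\label{eq:lip}
\rho(x+u)\le\rho(x)+K|u|\qquad(x,u\in\R^d_+).
\end{equation}
Every $x'\in\R^d_+$ close to $x$ satisfies $(1-\delta)x\prec x'$. Thus \eqref{eq:lip} shows that $\rho$ is upper semicontinuous on $\R^d_+$. It is continuous in the interior by convexity. Continuity on the boundary is proved in Proposition \ref{prop:LD} below.

\subsubsection{Upper deviations}
Choose $N=\sqrt n$ above. By \eqref{eq:inc} and Markov's inequality, $\sum_j\xi_j\le1$ except with probability $Kne^{-k^\kappa}$. The variables $\Delta_j\wedge M$ are $\cF_{w_{j+1}}$-measurable. By the Azuma--Hoeffding inequality, their sum exceeds the sum of their conditional means by $\e n$ with probability at most $\exp(-\e^2n^2/(2mM^2))\le\exp(-\e^2\sqrt n/K)$. The other terms of \eqref{eq:split} and the truncation are controlled by the tail bounds above. Hence, for $\e>0$ and $n\ge n_0(x,\e,q)$,
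\begin{equation}\label{eq:up}
\PP^\Gamma_\w\big(\tau_{w_0+\lfloor nx\rfloor}>n(\rho(x)+\e)\big)\le e^{-n^\kappa},
\end{equation}
uniformly in $\Gamma,\w,w_0$. By Corollary \ref{cor:lin}, $\tau_{nx}/n$ is bounded in $L^2$, so $\E(\tau_{nx}/n-\rho(x))_+\to0$. Since the means converge, we conclude that
\begin{equation}\label{eq:prob}
\tau_{nx}/n\to\rho(x)\quad\text{in }L^1(\PP).
\end{equation}

\subsection{Proof of Theorem \ref{thm:1}: continuity and (B)}
We need exponential bounds on the lower deviations. The coarse graining below adapts Kesten's argument for first passage percolation \cite{Ke}. For boundary continuity in directed percolation see \cite{Ma}.

\begin{proposition}\label{prop:LD}
\begin{enumerate}[(i)]
\item $\rho$ is continuous on $\R^d_+$.
\item For every $\e>0$ there are $\alpha,K_\e>0$ such that $G_\alpha(y)\le K_\e e^{-\alpha(\rho(y)-\e|y|)}$ for all $y\in\Z^d_+$.
\end{enumerate}
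\end{proposition}

\begin{proof}
We use induction on $d$. Part (i) is trivial for $d=1$.

\smallskip\noindent\emph{Proof of (i), assuming the proposition in dimension $d-1$.}
It suffices to prove lower semicontinuity at points with $x_d=0$. On the face $\{x_d=0\}$ the process is the $(d-1)$-dimensional one. Let $y=(y',m)$ with $m\ge1$. Iterating \eqref{eq:SL} with $D=\{z_d=0\}$ gives
\[
G_\alpha(y)\le\sum_{z^0+\dots+z^m=y'}\ \prod_{j=0}^mG_\alpha(z^j,0)\le\binom{|y|}m^{d}K_\e^{m+1}e^{-\alpha(\rho(y',0)-\e|y'|)},
\]
where we used (ii) in dimension $d-1$ and the subadditivity of $\rho$. Jensen's inequality and Corollary \ref{cor:SL}(i) give $\alpha\E\tau_y\ge-\ln G_\alpha(y)$. Taking $y=\lfloor nx\rfloor$ with $x=(x',x_d)$ and $x_d>0$, we get
\[
\rho(x)\ge\rho(x',0)-\e|x'|-\frac{x_d}\alpha\Big(\ln K_\e+d\ln\frac{e|x|}{x_d}\Big).
\]
The last term vanishes as $x_d\to0$, uniformly on bounded sets. Since $\rho(\cdot,0)$ is continuous and $\e$ is arbitrary, (i) follows.

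\smallskip\noindent\emph{Proof of (ii), assuming (i).}
By uniform continuity and homogeneity we can fix an integer $R$ such that
\begin{equation}\label{eq:R}
\rho(g)-\e R+2dK_0\le\rho(g+\one)-1\qquad\text{for all }g\in[0,R\one].
\end{equation}
Let $\ell$ be a large integer, $N=R\ell$ and $\mathbb L_j=\{z\in\Z^d_+:|z|=jN\}$ for $j\ge1$. A \emph{cell} with index $a\in\Z^d_+$ is a nonempty set $\mathbb L_j\cap(\ell a+[0,(\ell-1)\one])$. For cells $A\subset\mathbb L_j$ and $B\subset\mathbb L_{j+1}$, with indices $a$ and $b$, write $A\to B$ if some vertex of $A$ precedes some vertex of $B$. Then $g=b-a\in[0,R\one]$, so each $B$ has at most $J=(R+1)^d$ such $A$. Let $\sigma(A,B)\le\infty$ be the hitting time of $B$ when the only sources are $A\times\{0\}$.

\emph{Step 1.} Condition the seeded process below $\{|z|\ge jN\}$. The sources are the legal rings in $\mathbb L_j$, and they sit at vertices with no parent in that up-set. Let $\upsilon_A$ be the first legal ring in $A$. Split the sources by cells, and use Proposition \ref{prop:comp}(c) to compare those in $A$ with $A\times\{\upsilon_A\}$. This gives
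\[
\PP(\sigma_B\le t)\le q^{-1}\sum_{A\to B}\PP(\upsilon_A+\sigma(A,B)\le t),
\]
with independent summands $\upsilon_A$ and $\sigma(A,B)$. The ring at time $\upsilon_A$ creates a vacancy with probability $q$, so $\E e^{-\alpha\upsilon_A}\le q^{-1}\E e^{-\alpha\sigma_A}$. Therefore
\begin{equation}\label{eq:cells}
\E e^{-\alpha\sigma_B}\le q^{-2}\sum_{A\to B}\E e^{-\alpha\sigma_A}\;\E e^{-\alpha\sigma(A,B)} .
\end{equation}

\emph{Step 2.} We claim that
\[
\eta_\ell:=\sup_{A\to B}\PP\big(\sigma(A,B)\le\ell\rho(g)-\e N\big)\to0\qquad\text{as }\ell\to\infty .
\]
Translate $A$ and $B$ by $-\ell a$, which does not change the law of $\sigma(A,B)$. Now $A\subset[0,\ell\one]$. Consider the process under $\PP$, condition below the layer $\{|z|=\text{const}\}$ containing $A$, and let $s=dK_0\ell$. By Corollary \ref{cor:lin}, with probability at least $1/2$ every vertex of $A$ has a source before time $s$. This event is independent of the clocks above the layer. On it we compare the sources with $A\times\{s\}$ by (c). Using Corollary \ref{cor:lin} again at time $\tau_B$, we get
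\[
\tfrac q2\,\PP(\sigma(A,B)\le t)\le\PP(\tau_B\le t+s)\le\PP(\tau_{\ell(g+\one)}\le t+2s)+K_0e^{-s^\kappa}.
\]
For $t=\ell\rho(g)-\e N$, inequality \eqref{eq:R} gives $t+2s\le\ell(\rho(g+\one)-1)$. As $g$ takes finitely many values, the claim follows from \eqref{eq:prob}.

\emph{Step 3.} Choose $\zeta$ with $e^{\zeta\e}=2Jq^{-2}$. Then choose $\ell$ so large that $\eta_\ell\le e^{-\zeta\rho(g)/R}$ for all $g\in[0,R\one]$, and let $\alpha=\zeta/N$. We obtain $\E e^{-\alpha\sigma(A,B)}\le2e^{-\alpha(\ell\rho(g)-\e N)}$. By \eqref{eq:cells}, the subadditivity of $\rho$ and induction on $j$,
\[
\E e^{-\alpha\sigma_B}\le K_\e\,e^{-\alpha(\ell\rho(b)-2\e jN)}\qquad\text{for every cell }B\subset\mathbb L_j,
\]
where $K_\e$ is fixed by the case $j=1$. If $jN\le|y|<(j+1)N$, then $\sigma_y\ge\sigma_B$ for one of the at most $J$ cells $B\subset\mathbb L_j$ containing a vertex below $y$. For these cells $\ell\rho(b)\ge\rho(y)-KN$, by \eqref{eq:lip}. This proves (ii) with $2\e$ in place of $\e$.
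\end{proof}

We can now make \eqref{eq:up} uniform in the direction. Given $u\in\Z^d_+$ with $|u|\le n$, apply \eqref{eq:up} to $x=\delta\lfloor u/(\delta n)\rfloor$, which takes finitely many values. Cover the remaining distance, at most $d(\delta n+1)$, by Corollary \ref{cor:lin}. For small $\delta$, the uniform continuity of $\rho$ gives, for all $n\ge n_0(\e,q)$,
\begin{equation}\label{eq:upunif}
\PP^\Gamma_\w(\tau_{w_0+u}>\rho(u)+\e n)\le e^{-n^\kappa}\qquad(|u|\le n,\ w_0\text{ free or vacant}).
\end{equation}
In the other direction, Corollary \ref{cor:SL}(i) and Proposition \ref{prop:LD}(ii) give
\[
\PP(\tau_y\le\rho(y)-2\e|y|)\le K_\e e^{-\alpha\e|y|}.
\]
By Borel--Cantelli, $|\tau_y-\rho(y)|/|y|\to0$ almost surely as $|y|\to\infty$ in $\Z^d_+$. By uniform continuity the same holds in $\R^d_+$. Since $c|y|\le\rho(y)\le K|y|$ and all $\tau_y$ are finite, (B) follows.\qed

\subsection{Proof of Theorem \ref{thm:2}}
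Assume that $x_1=\|x\|_\infty=1$ and that $q$ is small. Note that $T(x)\ge2^{c\theta^2}$.

\subsubsection{Upper bound on $\rho(x)$}
Let $L=2^{\lceil3\theta\rceil}$ and $x^{(j)}=\lfloor jLx\rfloor$. When $x^{(j)}$ is vacant, $x^{(j)}+e_1$ is unconstrained. We apply Lemma \ref{lem:local} at this vertex, with $u=x^{(j+1)}-x^{(j)}-e_1$, to bound the further time $\tau$ needed to vacate $x^{(j+1)}$.

First take $k=\lceil q^{-2}\rceil$. Every $y\in u+[0,k\one]$ satisfies $L/2\le\|y\|_\infty\le2L$ and $y_i\ge Lx_i-1$. Hence $W(2^{-l}y)\ge2^{-d}W(2^{-l}Lx)$ for $l\ge0$, and Proposition \ref{prop:eig} gives $1/\lambda_*\le q^{-C}T(x)$. Thus $\tau$ exceeds $s_0=q^{-C'}T(x)$ with probability at most $3e^{-1/q}$, if $C'$ is large.

For $t\ge s_1=2^{4\theta^2}$ take instead $k=\lfloor t^{1/(4d)}\rfloor\ge|u|$ and use $\lambda_*\ge q\gamma_1\ge t^{-1/4}$. Then $\tau$ exceeds $t$ with probability at most $3e^{-qk}$, and the integral of this bound over $[s_1,\infty)$ is at most $1$. So the mean of $\tau$ is at most $s_0+3s_1e^{-1/q}+1\le2s_0$, whatever the configuration. Summing over $j$ gives $\rho(x)\le2s_0/L$.

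\subsubsection{Lower bound on $\rho(x)$}
Take $D$ and $C$ from Proposition \ref{prop:bott} and let $1/\alpha=q^{C+4}T(x)\ge1$. For $u\in D$ with $u_1=L_1-1$,
\[
G_\alpha(u)=\int_0^\infty\alpha e^{-\alpha t}\,\PP(\sigma_u\le t)\,dt\le2q^4\le q^3 .
\]
Let $\phi(y)=y_1/L_1-3\sum_{i\ge2}y_i/L_i$. We claim that $G_\alpha(y)\le q^{\phi(y)-1}$ for all $y\in\Z^d_+$. This is trivial for $y\in D$. For $y\notin D$ we use \eqref{eq:SL} and induction on $|y|$. The terms with $i=1$ have $\phi(z+e_1)\le1$ and $G_\alpha(z)\le q^3$. The terms with $i\ge2$ have $\phi(z+e_i)\le-2$. In both cases $G_\alpha(z)q^{-\phi(z+e_i)}\le q^2$. Since $d|D|q^2\le1$, the claim follows.

By Jensen's inequality and Corollary \ref{cor:SL}(i), $\alpha\E\tau_y\ge(\phi(y)-1)\ln(1/q)$. As $\phi(x)\ge1/(2L_1)\ge q/2$, we get $\rho(x)\ge q/(2\alpha)=\frac12q^{C+5}T(x)$.\qed

\begin{proof}[Proof of Corollary \ref{cor:1}]
Rescaling to $\|x\|_\infty=1$ changes $\rho$ by a bounded factor. We have $\log_2T(x)=\sum_{k\ge0}(\theta-\log_2W(2^kx))_+$, and only $O(\theta)$ terms are nonzero. In case (i), $\log_2W(2^kx)=d'k-\frac{d'+1}2\log_2\theta+O(1)$ for $k\ge\log_2\theta$. For smaller $k$ the same holds with error $O(\log\theta)$. Hence $\log_2T(x)=(\theta+\frac{d'+1}2\log_2\theta)^2/(2d')+O(\theta)$. In case (ii), $\log_2W(2^kx)=\sum_i(k-\log_2(1/x_i))_++O(\log\theta)$, and $\theta^{-2}\log_2T(x)$ is, up to $o(1)$, a Riemann sum for the integral.
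\end{proof}

\subsection{Proof of Theorem \ref{thm:3}}
Considering $y=n\one$ shows that $t_n\ge cn$, and $t_n\le Kn$ since $0\in\Gamma_n$.

For the upper bound, let $\tilde\w_y=\w_y(t)$ if $y$ has a legal ring before $t$, and let $\tilde\w_y$ be an independent Bernoulli($p$) variable otherwise. Applying (F) in lexicographic order shows that $\tilde\w$ has law $\mu$. The legal rings at $y$ do not depend on $\w_y$, and if $\w_y=1$ the first one occurs no later than $\tau_y$. Hence
\[
d_n(t)\le\sum_{y\in\Lambda_n}\sup_\w\PP^{\Gamma_n}_\w(\tau_y>t).
\]
For $t=(1+\e)t_n$ this tends to zero by \eqref{eq:upunif}, applied with $w_0$ equal to the optimal $z\in\Gamma_n$.

For the lower bound, start from $\w^*$ and let $y$ attain the maximum in $t_n$. Then $|y|\ge t_n/K$, so for some $i$ the segment $I=\{y-je_i:0\le j\le\sqrt n\}$ lies in $\Lambda_n$. By \eqref{eq:lip}, $\rho(y'-z)\ge t_n-K\sqrt n$ whenever $y'\in I$, $z\in\Gamma_n$ and $z\prec y'$. Corollary \ref{cor:SL}(i) and Proposition \ref{prop:LD}(ii) then show that $\PP^{\Gamma_n}(\tau_I\le(1-\e)t_n)$ is exponentially small in $n$. On the other hand $\mu(I\text{ is filled})\to0$.\qed

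\section{Proof of Propositions \ref{prop:eig} and \ref{prop:bott}}\label{sec:tech}
Throughout this section $q$ is small, depending on $d$.

\subsection{Proof of Proposition \ref{prop:eig}}\label{sec:eig}
We use the bisection method of \cite{CMRT}. As in \cite{CFM2}, the gain comes from the many positions available to the intermediate vacancy. The new point is to keep all displacements in a slowly growing ellipsoid, whose curvature produces the factors $\sqrt\theta$ in $W$.

Fix $f$. For disjoint $A,B\subset[0,y]$ let $\cE(A,B)=\mu(1_A\Var_Bf)$, where $1_A$ is the indicator that $A$ contains a vacancy. By the union bound and the Efron--Stein inequality, $\cE$ is subadditive under partitions of $A$ and of $B$. The two block inequality \cite[Proposition 4.4]{CMRT} states that, for disjoint $M$ and $B$,
\begin{equation}\label{eq:2block}
\Var_{M\cup B}f\le\frac2{\mu(1_M)}\,\mu_{M\cup B}\big(\Var_Mf+1_M\Var_Bf\big).
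\end{equation}
The left side is at least $\mu_{M\cup B}(\Var_Bf)$, and $\mu(1_M)\ge\frac12\min\{1,q|M|\}$. So for disjoint $A,M,B$,
\begin{equation}\label{eq:tri}
\cE(A,B)\le4\max\Big\{1,\frac1{q|M|}\Big\}\big(\cE(A,M)+\cE(M,B)\big).
\end{equation}

\subsubsection{Admissible pairs}
Let $n=600\theta$. At level $k\ge0$ the \emph{active} coordinates are $I_k=\{i:2^{-k}y_i\ge n^2\}$. Let $k_0\le4\theta$ be the first level with $I_k=\emptyset$. For $g\in\Z^d$ put $[g]_k=(2^kg_i/y_i)_{i\in I_k}$. For $w\in\R^{I_k}$ with $\|w\|_2\le1$ define
\[
\|h\|_w=\max\{n|\langle w,h\rangle|,\sqrt n\|h\|_2\},\qquad
P_k(w)=\{g\in\Z^d:\ g_i=0\text{ for }i\notin I_k,\ \|[g]_k\|_w\le1\}.
\]
Note that $\|h\|_w\le n\|h\|_2$. If $\|h\|_w\le5$, then
\begin{equation}\label{eq:norm}
\|w+h\|_2^2\le\|w\|_2^2+35/n,\qquad\|\cdot\|_{w+h}\le6\|\cdot\|_w .
\end{equation}
A symmetric convex body of volume $v$ in $\R^j$ contains at least $2^{-j}v$ lattice points. Indeed, some translate of half the body contains that many, and their differences lie in the body. Therefore, for $k<k_0$,
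\[
|P_k(w)|\ge cV_k,\qquad V_k:=n^{-(|I_k|+1)/2}\prod_{i\in I_k}2^{-k}y_i .
\]

For $k\le k_0$, call a pair $(A,B)$ of subsets of $[0,y]$ \emph{$k$-admissible} if there are distinct $a\in A$ and $b\in B$ such that, with $w=[b-a]_k-\one$,
\[
\|w\|_2^2\le35k/n,\qquad0\le b_i-a_i\le2n^2\ \ (i\notin I_k),\qquad A-a,\ B-b\subset P_k(w).
\]
Here $35k/n\le1/4$. Let $R_k$ be the maximum of $\cE(A,B)$ over the $k$-admissible pairs. The pair $(\{0\},\{y\})$ is $0$-admissible.

\subsubsection{The recursive step}
Let $(A,B)$ be $k$-admissible with $k<k_0$. Define $m_i=\lfloor(a_i+b_i)/2\rfloor$ for $i\in I_k$ and $m_i=a_i$ otherwise, and let $M=m+P_k(w)$. For $a'\in A$ and $m'\in M$,
\[
2[m'-a']_k=\one+w+h,\qquad h=2[m'-m]_k-2[a'-a]_k+[2m-a-b]_k .
\]
The entries of the last vector have modulus at most $n^{-2}$, so $\|h\|_w\le5$. The same holds for $2[b'-m']_k$ with $b'\in B$. By \eqref{eq:norm}, $\|w+h\|_2^2\le35(k+1)/n\le1/4$. In particular $a'\prec m'\prec b'$, strictly in the active coordinates. So $M\subset[0,y]$, and $A,M,B$ are disjoint.

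If $I_{k+1}=I_k$, partition each of $A,M,B$ into at most $C$ pieces of diameter at most $1/12$ for $\|[\cdot]_k\|_w$. Since $[\cdot]_{k+1}=2[\cdot]_k$, \eqref{eq:norm} shows that the resulting pieces of $(A,M)$ and of $(M,B)$ form $(k+1)$-admissible pairs.

If $I_{k+1}\ne I_k$, use instead at most $n^C$ pieces, of diameter at most $1/(2n)$ for $\|[\cdot]_k\|_2$, on which the coordinates in $I_k\setminus I_{k+1}$ are constant. In those coordinates the displacements lie in $[0,2n^2]$. Dropping them does not increase $\|w+h\|_2$. So the pairs of pieces are again $(k+1)$-admissible.

By \eqref{eq:tri}, $R_k\le C\max\{1,1/(qV_k)\}R_{k+1}$, with an extra factor $n^C$ for at most $d$ values of $k$.

\subsubsection{Conclusion}
The $k_0$-admissible pairs are singletons $a\prec b$ with $1\le|b-a|\le2dn^2$. Bisect an oriented path from $a$ to $b$ repeatedly, using \eqref{eq:tri} with $|M|=1$ and $\cE(\{z\},\{z+e_i\})\le\cD(f)$. This gives $R_{k_0}\le(8/q)^{2\log_2n+C}\cD(f)$. Hence
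\[
R_0\le q^{-C}\,q^{-2\log_2n}\prod_{k<k_0}\max\Big\{1,\frac1{qV_k}\Big\}\;\cD(f).
\]
For $k<k_0$ we have $W(2^{-k}y)\le CV_k$, unless some $2^{-k}y_i$ lies in $[1,n^2)$. That happens for at most $C\log\theta$ levels, and then $W(2^{-k}y)\le n^CV_k$. There are at least $2\log_2n-1$ levels with $k_0\le k\le\log_2\|y\|_\infty$, and for them $W(2^{-k}y)\le n^C$. Since $n^{C\log\theta}\le1/q$, we find that $R_0$ is at most $\cD(f)$ times the bound claimed in the proposition. Finally, \eqref{eq:2block} with $M=\{0\}$ and $B=\{y\}$ gives, for $f$ vanishing on $\{\w_y=0\}$,
\[
q\mu(f^2)=\mu(\Var_yf)\le\tfrac2q\big(\cD(f)+R_0\big).\qed
\]

\subsection{Proof of Proposition \ref{prop:bott}}\label{sec:bott}
In \cite{CFM1,CFM2} a bottleneck is built by removing vacancies in the order of their distance to a lower vacancy. We use the same idea, with the distance replaced by a function $\nu$ that accounts for entropy in all directions at once. For $z\ge0$ let
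\[
\beta(z)=\log_2\frac{z+16}{\sqrt{\log_2(z+16)}},\qquad\varphi(z)=\int_0^z\frac{\beta(s)}{s+16}\,ds .
\]
We have $\beta\ge3$ and $0<(z+16)\beta'(z)<3/2$. It follows that $\varphi$ is increasing and concave, and
\begin{equation}\label{eq:phi}
|\varphi''(z)|\ge\frac{\beta(z)}{2(z+16)^2},\qquad\frac{\varphi'(z)^2}{|\varphi''(z)|}\le\beta(z)+3,\qquad c\,2^{\beta(z)}\le e^{\varphi(z)-\varphi(z/2)}\le2^{\beta(z)} .
\end{equation}
With $\Theta=\theta+\frac12\log_2\theta$ define, for $u\in\R^d_+$,
\[
H(u)=\exp\Big(\frac1\Theta\sum_i\varphi(u_i)\Big),\qquad\nu(u)=\frac{|u|}{H(u)},\qquad\eta(u)=1-\frac1\Theta\sum_i(\beta(u_i)+3).
\]

\begin{definition}[Chains]
A \emph{chain} of length $J$ is a sequence of pairs of vertices $(a_0,b_0),\dots,(a_J,b_J)$ such that $a_0$ is a parent of $b_0$, and each $(a_{j+1},b_{j+1})$ equals $(a_j-s,b_j)$ or $(a_j,b_j+s)$ for some $s\in\Z^d_+\setminus\{0\}$ with $\nu(s)\le\nu(b_j-a_j)$. It involves $J+2$ distinct vertices. Let $r(u)$ be the sum of $q^J$ over all chains ending at $(0,u)$.
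\end{definition}

\subsubsection{Reaching $u$ requires a chain of vacancies}
\begin{lemma}\label{lem:chain}
If $|u|\ge2$ and $[0,u]$ has at most $1/q$ vertices, then $\PP(\sigma_u\le t)\le4(1+t)q^{-2}r(u)$.
\end{lemma}

\begin{proof}
List the pairs $(z,z')\ne(0,u)$ of distinct vertices $z\prec z'$ of $[0,u]$ in nondecreasing order of $\nu(z'-z)$. Given a configuration $\w$ on $[0,u]$ with $\w_0=0$, process the pairs in turn, filling $z'$ whenever $z$ and $z'$ are both vacant. Let $\Phi(\w)$ be the final state of $u$. Vacancies are never created, so a pair which is vacant at both ends has not been processed.

Suppose that $b_0$ has a vacant parent $a_0$ in $\w$, and that flipping $b_0$ changes $\Phi$. We claim that some chain leads from $(a_0,b_0)$ to $(0,u)$ and has all its vertices, except possibly $b_0$, vacant in $\w$.

Run the procedure on the two configurations together. They always agree outside $b_0+\Z^d_+$. We show that at each stage, for every vertex $b$ at which they disagree, there are $a\prec a_0$ vacant in both and a chain of the required kind from $(a_0,b_0)$ to $(a,b)$. This holds initially. Such a pair $(a,b)$ is vacant at both ends in one configuration, so it is unprocessed. When $(z,z')$ is processed, only two situations need attention.
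\begin{itemize}
\item The vertex $z'=a$ of such a pair $(a,b)$ is filled. Then $z$ is vacant in both configurations. Since $a\ne0$, the pair $(a,b)$ comes later in the list, so $\nu(a-z)\le\nu(b-a)$. Extend the chain to $(z,b)$.
\item A new disagreement appears at $z'$. Then $z'$ was vacant in both configurations, and $z=b$ is a disagreement with some pair $(a,b)$. Since $b\ne u$, this pair comes later in the list. Extend its chain to $(a,z')$.
\end{itemize}
At the end $u$ is a disagreement and its pair is unprocessed, so that pair is $(0,u)$. This proves the claim.

Now follow the seeded process on $\Lambda=[0,u]\setminus\{0,u\}$, declaring $u$ vacant. Initially $\Phi=0$. Just before $\sigma_u$ the vertex $u$ has a vacant parent, and flipping $u$ would give $\Phi=1$. So one of these legal flips changes $\Phi$. By time $\sigma_u$ the process in $\Lambda$ has therefore visited the set $\mathcal A$ of configurations in which some chain ending at $(0,u)$ has all its vertices, other than $0,u,b_0$, vacant. Clearly $\mu(\mathcal A)\le r(u)/q$. Started from $\mu$, the process in $\Lambda$ is stationary, so it visits $\mathcal A$ by time $t$ with probability at most $(1+t|\Lambda|)\mu(\mathcal A)$. The filled configuration has measure $p^{|\Lambda|}\ge1/4$, and the lemma follows.
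\end{proof}

\subsubsection{Counting chains}
\begin{lemma}\label{lem:count}
If $u\in\Z^d_+\setminus\{0\}$ and $\eta(u)\ge\theta^{-1/2}$, then $r(u)\le q^{-C}\nu(u)^{-\Theta}$.
\end{lemma}

\begin{proof}
Let $\chi(u)=\exp(-C_*\Theta\sqrt{\eta(u)})$, where $C_*=C_*(d)$ is chosen below. This function is increasing in each coordinate and lies between $e^{-C_*\Theta}$ and $1$. We prove by induction on $|u|$ that
\begin{equation}\label{eq:ind}
r(u)\le Z\,\chi(u)\,\nu(u)^{-\Theta},\qquad Z=(4d)^\theta\,\theta^{\log_2\theta}\,e^{C_*\Theta}\le q^{-C}.
\end{equation}

Suppose first that $|u|<\theta$. Since $H$ is increasing, $\nu$ is subadditive. So $\nu(b_j-a_j)$ at most doubles at each step of a chain, and $J\ge\log_2\nu(u)$. A chain is specified by an oriented path, a subset of its vertices, and the side on which each step is made. Hence there are at most $(4d)^{|u|}$ chains, and $r(u)\le(4d)^\theta\nu(u)^{-\theta}$. As $\nu(u)\le\theta$, this implies \eqref{eq:ind}.

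Now let $|u|\ge\theta$. Assume that $u_1$ is the largest coordinate and write $\eta=\eta(u)$. Removing the last step of the chain and using the induction hypothesis,
\begin{equation}\label{eq:rec}
r(u)\le2qZ\sum_{m\in[0,u]\setminus\{0,u\}}\chi(m)\max\{\nu(m),\nu(u-m)\}^{-\Theta}.
\end{equation}
Put $v=u/2$ and $m=v+h$. We bound the maximum from below in two ways.

For real $z$ with $0\prec z\prec u$, the Cauchy--Schwarz inequality and \eqref{eq:phi} give
\[
\frac{D^2H(z)[h,h]}{H(z)}=\frac1\Theta\sum_i\varphi''(z_i)h_i^2+\frac1{\Theta^2}\Big(\sum_i\varphi'(z_i)h_i\Big)^2\le-\frac\eta\Theta\sum_i|\varphi''(z_i)|h_i^2 .
\]
So $H$ is concave on this box. For $z=v+sh$ with $|s|\le1/2$ we have $u/4\prec z$. By \eqref{eq:phi}, $H(z)\ge H(v)/2$ and $|\varphi''(z_i)|\ge c\beta(u_i)/(u_i+16)^2$. Consequently
\[
H(v+h)+H(v-h)\le2H(v)\Big(1-\frac{c\eta}\Theta\sum_iQ_i\Big),\qquad Q_i=\frac{\beta(u_i)h_i^2}{(u_i+16)^2}.
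\]
The first bound is then
\[
\max_\pm\nu(v\pm h)\ge\frac{|u|}{H(v+h)+H(v-h)}\ge\nu(v)\exp\Big(\frac{c\eta}\Theta\sum_iQ_i\Big).
\]

For the second, let $\psi_1=|v|^{-1}\sum_ih_i$ and $\psi_2=\Theta^{-1}\sum_i\varphi'(v_i)h_i$. Both lie in $(-1,1)$. By concavity $H(v\pm h)\le H(v)(1\pm\psi_2)$, and so
\[
\max_\pm\nu(v\pm h)\ge\nu(v)\max_\pm\frac{1\pm\psi_1}{1\pm\psi_2}\ge\nu(v)\,e^{|\psi_1-\psi_2|/4}.
\]
The geometric mean of the two bounds gives
\begin{equation}\label{eq:gauss}
\max\{\nu(m),\nu(u-m)\}^{-\Theta}\le\nu(v)^{-\Theta}\exp\Big(-c\Theta|\psi_1-\psi_2|-c\eta\sum_iQ_i\Big).
\end{equation}

Since $\varphi'$ is decreasing, $|v|\varphi'(v_1)\le\sum_iv_i\varphi'(v_i)\le(1-\eta)\Theta$. So the coefficient of $h_1$ in $\psi_1-\psi_2$ is at least $\eta/|v|$. With the other coordinates fixed,
\[
\sum_{m_1}e^{-c\Theta|\psi_1-\psi_2|}\le\frac{Cu_1}{\eta\theta}\le\frac{C\,2^{\beta(u_1)}}{\eta\sqrt\theta},
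\qquad\text{while}\qquad
\sum_{m_i}e^{-c\eta Q_i}\le\frac{C\,2^{\beta(u_i)}}{\sqrt\eta}\quad(i\ge2).
\]
Moreover \eqref{eq:phi} and $2^\Theta=\sqrt\theta/q$ give $\nu(v)^{-\Theta}\le Cq^{-1}\sqrt\theta\,\nu(u)^{-\Theta}\prod_i2^{-\beta(u_i)}$. Inserting these estimates in \eqref{eq:rec} and \eqref{eq:gauss}, we obtain
\[
r(u)\le C_1\eta^{-d}\,Z\,\nu(u)^{-\Theta}\max_m\chi(m)e^{-c\eta Q_1},
\]
where $C_1$ does not depend on $C_*$.

It remains to show that the maximum is at most $\chi(u)\eta^d/C_1$. If $m_1\le3u_1/4$, then $\eta(m)\ge\eta+c/\Theta$, so $\chi(m)\le\chi(u)e^{-cC_*/\sqrt\eta}$. This suffices if $C_*$ is large. If $m_1>3u_1/4$, then $\chi(m)\le\chi(u)$ and $Q_1\ge c\beta(u_1)$. When $\eta\ge1/2$ we have $\eta\beta(u_1)\ge c\log\theta$, because $u_1\ge\theta/d$. When $\eta<1/2$ we have $\beta(u_1)\ge c\theta$, hence $\eta\beta(u_1)\ge c\sqrt\theta$, while $\eta^d\ge\theta^{-d/2}$. In both cases $e^{-c\eta Q_1}\le\eta^d/C_1$ for small $q$.
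\end{proof}

\subsubsection{Choice of the box}
Let $k$ be the largest integer with $W(2^kx)\le2^{\theta-2\sqrt\theta}$, so that $c\theta\le k\le2\theta$. Let $D=[0,\bar u]$, where $\bar u_1=2^k$ and $\bar u_i=\lfloor12d\,2^kx_i\rfloor$ for $i\ge2$. Then $L_i=\bar u_i+1\ge6d\,x_iL_1$ for $i\ge2$. Moreover
\[
\prod_i(\bar u_i+16)\le C\theta^dW(2^kx)\le2^{\theta-\frac32\sqrt\theta}.
\]
So $|D|\le1/q$ and $\eta\ge\theta^{-1/2}$ on $D$. By Lemmas \ref{lem:chain} and \ref{lem:count}, it suffices to show that $\nu(u)^\Theta\ge q^CT(x)$ for $u\in D$ with $u_1=2^k$.

We have $\varphi(u_i)\le\varphi(2^kx_i)+C\theta$ and $\varphi(x_i)\le C$. Telescoping with \eqref{eq:phi},
\[
\nu(u)^\Theta\ge q^C\prod_{j=1}^k\Big(\frac{\sqrt\theta}q\prod_i2^{-\beta(2^jx_i)}\Big).
\]
For $z\le1$, $2^{\beta(z)}\le C$. For $z>1$, $2^{\beta(z)}\le C(1+z/\sqrt\theta)\sqrt{\theta/\log_2(2z)}$. For fixed $i$, the product of the last square roots over the values $z=2^jx_i>1$ is at most $\max_l\sqrt{\theta^l/l!}\le e^{\theta/2}$. Also $\prod_i(1+2^jx_i/\sqrt\theta)\le\sqrt\theta\,W(2^jx)$. Hence
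\[
\nu(u)^\Theta\ge q^C\prod_{j=1}^k\frac1{qW(2^jx)} .
\]
This product consists of the factors of $T(x)$ with $1\le j\le k$. The factor with $j=0$ is at most $1/q$. For $j>k$ we have $qW(2^jx)\ge2^{-2\sqrt\theta}(3/2)^{j-k-1}$. So at most $C\sqrt\theta$ further factors exceed $1$, and each is at most $2^{2\sqrt\theta}$. Their product is at most $q^{-C}$.\qed

\appendix
\section{The local hitting time bound}

\begin{proof}[Proof of Lemma \ref{lem:local}]
Let $\Delta=\{z\in[0,x]:|x-z|\le k\}$. We first show that, at any fixed time $s$, the probability that no vertex of $\Delta$ is unconstrained is at most $p^k$ (cf.\ \cite[Lemma 4.1]{CFM3}). We may assume that $\Delta$ contains no free vertex. Then $k<|x|$, and $x$ has a vacant parent at time $0$.

Call $\{z\in[0,x]:|x-z|=j\}$ level $j$. On the event in question, levels $1,\dots,k+1$ are filled at time $s$. So level $1$ has had a legal ring. That ring required a vacancy in level $2$, which must therefore have had a legal ring too, and so on. Thus each of the levels $1,\dots,k$ has had a legal ring and is filled at time $s$. By (F), given the clocks and the coins in the levels of larger index, each of these events has probability at most $p$. This proves the bound.

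By Markov's inequality, with probability at least $1-2p^k$ some $z\in\Delta$ is unconstrained for a total time at least $t'=t/(2(k+1)^d)$ during $[0,t]$. Fix $z$ and condition on the clocks and coins outside $z+\Z^d_+$. This determines when $z$ is unconstrained. The process in $\Lambda=[z,x+u]$ becomes a Markov chain with piecewise constant generators, all reversible with respect to $\mu$. Kill it when $x+u$ is vacant. The killed semigroups are contractions of $L^2(\mu)$. While $z$ is unconstrained, the Dirichlet form dominates the one defining $\lambda(x+u-z)$, so they contract at rate at least $\lambda_*$. On the event that $z$ is unconstrained for a time at least $t'$, the conditional probability of $\{\tau_{x+u}>t\}$ is therefore at most $e^{-\lambda_*t'}$ for the initial law $\mu$ on $\Lambda$. For the initial state $\w$ it is at most $(pq)^{-|\Lambda|}e^{-\lambda_*t'}$. A union bound over $z\in\Delta$ completes the proof.
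\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lin}]
Use Lemma \ref{lem:local} with $u=0$, $k=\lfloor t^{1/(4d)}\rfloor$ and $\lambda_*\ge q\gamma_1$. The time needed to vacate an unconstrained vertex is then stochastically dominated by a fixed variable $X$ with $\PP(X>t)\le Ke^{-t^\kappa}$. This settles the case $u=0$. Otherwise follow an oriented path from $x$ to $x+u$. By the strong Markov property, $\tau_{x+u}$ is dominated by a sum of $|u|+1$ independent copies of $X$. For $t\ge4|u|\,\E X$, truncate them at $t^{1/4}$ and apply Hoeffding's inequality. This gives the bound $Kt\,e^{-t^{\kappa/4}}+e^{-\sqrt t/K}$, and the claim follows with a smaller $\kappa$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AD} D. Aldous and P. Diaconis, The asymmetric one-dimensional constrained Ising model: rigorous results, \emph{J. Stat. Phys.} 107 (2002).
\bibitem{Bl} O. Blondel, Front progression in the East model, \emph{Stochastic Process. Appl.} 123 (2013).
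\bibitem{CaM} C. Campailla and F. Martinelli, Cutoff for East models, arXiv:2504.05760.
\bibitem{CMRT} N. Cancrini, F. Martinelli, C. Roberto and C. Toninelli, Kinetically constrained spin models, \emph{Probab. Theory Related Fields} 140 (2008).
\bibitem{CFM1} P. Chleboun, A. Faggionato and F. Martinelli, Time scale separation and dynamic heterogeneity in the low temperature East model, \emph{Comm. Math. Phys.} 328 (2014).
\bibitem{CFM2} P. Chleboun, A. Faggionato and F. Martinelli, Relaxation to equilibrium of generalized East processes on $\Z^d$: renormalization group analysis and energy-entropy competition, \emph{Ann. Probab.} 44 (2016).
\bibitem{CFM3} P. Chleboun, A. Faggionato and F. Martinelli, Mixing time and local exponential ergodicity of the East-like process in $\Z^d$, \emph{Ann. Fac. Sci. Toulouse Math.} 24 (2015).
\bibitem{CM} Y. Couzini\'e and F. Martinelli, On a front evolution problem for the multidimensional East model, \emph{Electron. J. Probab.} 27 (2022), no.~143.
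\bibitem{GLM} S. Ganguly, E. Lubetzky and F. Martinelli, Cutoff for the East process, \emph{Comm. Math. Phys.} 335 (2015).
\bibitem{HT} I. Hartarsky and C. Toninelli, \emph{Kinetically constrained models}, arXiv:2412.13634.
\bibitem{Ke} H. Kesten, Aspects of first passage percolation, \emph{Lecture Notes in Math.} 1180, Springer, 1986.
\bibitem{LS} N. Lin and A. Smith, Cutoff and a limit shape for the North-East model in the open ergodic regime, arXiv:2612.15842.
\bibitem{Ma} J. B. Martin, Limiting shape for directed percolation models, \emph{Ann. Probab.} 32 (2004).
\bibitem{Si} B. Simon, Correlation inequalities and the decay of correlations in ferromagnets, \emph{Comm. Math. Phys.} 77 (1980).
\bibitem{SL1} A. Sudbury and P. Lloyd, Quantum operators in classical probability theory II. The concept of duality in interacting particle systems, \emph{Ann. Probab.} 23 (1995).
\bibitem{SL2} A. Sudbury and P. Lloyd, Quantum operators in classical probability theory IV. Quasi-duality and thinnings of interacting particle systems, \emph{Ann. Probab.} 25 (1997).
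\end{thebibliography}

\end{document}
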